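\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{corollary}[theorem]{\sc Corollary}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\bT{\mathbb T}\def\bH{\mathbb H}
\def\cD{\mathcal D}\def\cL{\mathcal L}\def\cR{\mathcal R}
\def\e{\varepsilon}\def\w{\omega}\def\one{\mathbf 1}
\def\sd{\mathbin{\triangle}}

\begin{document}

\title[Non-existence of interface states]{Non-existence of interface states in planar Ising ferromagnets with stationary couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Aizenman--Higuchi theorem, bi-infinite geodesic, disordered ferromagnet, Dobrushin state, Gibbs measure, interface}
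\subjclass[2020]{60K35, 60K37, 82B44}

\begin{abstract}
Consider the nearest-neighbor Ising ferromagnet on $\Z^2$ whose couplings form an integrable stationary field, with at most one infinite component of positive couplings. We prove that at every positive temperature, almost surely, all Gibbs measures are mixtures of the plus and minus states. This settles the positive-temperature form of the bi-infinite geodesic problem, and it extends the Aizenman--Higuchi theorem to disordered, diluted and quasi-periodic media. No independence, mixing or lattice symmetry is assumed, and the critical temperature is included.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Infinite interfaces in disordered magnets}
Furstenberg's question on bi-infinite geodesics in planar first-passage percolation (FPP) is also a question about magnets. If the edge weights are read as couplings of an Ising ferromagnet on the dual lattice, then a bi-infinite geodesic is the domain wall of a nonconstant ground state \cite[Ch.~1]{New}. The physical issue is whether an inhomogeneous two-dimensional medium can hold an infinite domain wall in place.

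At zero temperature much is now known for independent weights. Bi-infinite geodesics were excluded in the exponential corner growth model by Basu, Hoffman and Sly \cite{BHS} and by Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}. A recent preprint of OpenAI \cite{OAI} excludes them in planar FPP with i.i.d.\ continuous weights under a moment condition.

At positive temperature, ground states are replaced by Gibbs measures, and the question is whether there are any besides the mixtures of the plus and minus states. For constant couplings there are none, by the theorem of Aizenman \cite{Aiz80} and Higuchi \cite{Hig}. The classical argument compares a Gibbs measure with its translates and reflections. In a fixed sample of a disordered medium these comparisons are unavailable. Moreover, an interface is free to choose its position and direction according to the sample. This paper shows that the conclusion holds nevertheless, in stationary media of essentially arbitrary type.

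\subsection{Main result}
Let $J=(J_e)$ be nonnegative random couplings on the nearest-neighbor edges of $\Z^2$. We assume the following throughout.
\begin{enumerate}[{\rm(H1)}]
\item The law of $J$ is invariant under the translations of $\Z^2$, and $\E J_e<\infty$ for each edge $e$.
\item Almost surely the graph $\{e:J_e>0\}$ has at most one infinite component.
\end{enumerate}
A {\it Gibbs measure} at inverse temperature $\beta$ is a probability measure on $\{-1,1\}^{\Z^2}$ under which, given the spins outside any finite set, the spins inside have law proportional to
\[
\exp\Bigl(\beta\sum J_{\{z,z'\}}\sigma_z\sigma_{z'}\Bigr).
\]
The sum runs over the edges that meet the set. The Gibbs measures obtained from constant boundary conditions are denoted by $\mu^+$ and $\mu^-$. They depend on $\beta J$ and may coincide.

\begin{theorem}\label{th:main}
Assume {\rm(H1)} and {\rm(H2)}, and let $0<\beta<\infty$. For almost every $J$, every Gibbs measure equals $\alpha\mu^++(1-\alpha)\mu^-$ for some $\alpha\in[0,1]$.
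\end{theorem}

Hypothesis (H2) only prevents the medium from falling apart into several infinite magnets. It holds if the couplings are positive, and it holds if they are i.i.d. So the theorem covers the random-bond model with any coupling law of finite mean, including the Ising model on a percolation cluster. It also covers positive integrable couplings that are layered, or periodic with no symmetry of the unit cell, or quasi-periodic with almost any phase.

In this generality the theorem has no zero-temperature counterpart, since constant couplings have many bi-infinite geodesics. Thermal fluctuations take over the role that independence of the weights plays in FPP.

The theorem has a finite-volume form, which says that no boundary condition can steer an interface through a given edge.

\begin{corollary}\label{cor:main}
For almost every $J$ and every edge $e$, the probability that $e$ lies on a contour that reaches the boundary of $[-n,n]^2$ tends to zero as $n\to\infty$, uniformly over all boundary conditions.
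\end{corollary}

The proof gives no rate of convergence. It uses the ferromagnetic sign of the couplings and the two-valued spins, and says nothing about spin glasses or Potts models.

\subsection{Related work}
Georgii and Higuchi \cite{GH} simplified the proof of the Aizenman--Higuchi theorem and extended it to other periodic lattices with reflection symmetries. Coquille and Velenik \cite{CV} gave a quantitative version for the homogeneous model. Raoufi \cite{Rao} classified the invariant Gibbs measures on transitive amenable graphs. For disordered ferromagnets, Wehr and Wasielak \cite{WW} proved that translation-covariant ground states are constant, while Bassan, Gilboa and Peled \cite{BGP} constructed nonconstant ground states in dimensions four and higher.

The closest positive-temperature results concern directed polymers, which model a single interface without overhangs. Janjigian and Rassoul-Agha \cite{JR} excluded certain classes of bi-infinite polymer measures for general weights. Busani and Sepp\"al\"ainen \cite{BS} excluded all nontrivial ones for inverse-gamma weights, by the method of \cite{BBS}.

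Our last step follows the general plan of \cite{BBS}: cut the plane along a vertical line, and use planar ordering to compare the free-energy increments that come from the two sides. The random walk estimates of \cite{BBS} are replaced by a telescoping sum. A telescoping bound along a line, combined with a proof that distinct objects carry distinct labels, is also the final mechanism of \cite{OAI}. There the lower bound comes from resampling independent weights, and the geometry comes from the structure theory of geodesic rays. Neither is available here.

Three further ingredients are needed.
\begin{enumerate}[(i)]
\item Arbitrary boundary conditions are reduced to those with two sign changes. This step assumes no decay of correlations and no bound on the number of interfaces.
\item The mixed differences of the interface free energy define a measure on pairs of boundary points, analogous to the Crofton measure on lines. Its total mass is of the order of the perimeter, and each pinned site requires a fixed amount of it. Sampling from this measure produces a stationary family of interface states with asymptotic slopes.
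\item Positivity of the surface tension is deduced from pinning. This is what allows all temperatures to be treated together.
\end{enumerate}
We borrow the arc-splitting argument of Glazman, Harel and Zelesko \cite{GHZ}, the exchange of spins between two copies from \cite{vdB,She}, and the comparison of two copies whose interfaces keep meeting from \cite{Aiz80,GH}. The passage to a stationary limit by averaging is in the spirit of Damron and Hanson \cite{DH}. Other sources are credited where they are used.

\subsection{Notation and conventions}\label{s:not}
We absorb $\beta$ into $J$. Positive constants $c,C$ may change from line to line, and $|\cdot|$ is the supremum norm. A {\it box} $\Lambda$ is a lattice rectangle, and $\partial\Lambda\subset\Lambda$ is its boundary circuit. $B_r(z)$ is the box of radius $r$ about $z$, and $B_r=B_r(0)$. For an edge $f$, the box $B_r(f)$ is centered at the lower or left endpoint of $f$. We write $\Lambda_n\uparrow\Z^2$ if every finite set lies in $\Lambda_n$ for large $n$. For a set $U$ of sites put $J(U)=\sum_{z\in U}\sum_{e\ni z}J_e$. The Ising measure in $\Lambda$ with the spins on $\partial\Lambda$ fixed to $\tau$ is $\mu^\tau_\Lambda$.

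Add to $\Z^2$ the diagonals $\{z,z+(1,1)\}$ with coupling $0$. This gives a triangulation $\bT$ and leaves the model unchanged. Paths and clusters of spins refer to $\bT$. We identify an edge of $\bT$ with its midpoint. Joining the center of each triangle to its three edges by three {\it links} gives a planar graph $\bH$ of maximal degree three. The links at the edges whose endpoints have opposite spins form disjoint curves, the {\it contours}. A bi-infinite contour is an {\it interface}. An interface exists if and only if there are infinite clusters of both signs. In a box, $\Gamma$ denotes the union of the contours that end on the boundary.

Given the spins, declare each edge $e$ whose endpoints agree {\it open} with probability $\kappa_e=1-e^{-2J_e}$, independently. This is the Edwards--Sokal coupling with the random-cluster model \cite{Gri}. In a box we use only the edges that have an endpoint off $\partial\Lambda$. Let
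\[
\pi^\tau_\Lambda(f)=P\{\text{open paths join the two endpoints of $f$ to boundary sites of opposite signs}\}.
\]

We use standard facts about Gibbs measures \cite{FV,GHM}. Every Gibbs measure is a mixture of extremal ones, namely its conditional laws given the tail. Extremal measures are tail trivial, and so is a product of two of them. They satisfy the FKG inequality, also after conditioning on finitely many spins. Finally, for independent samples $\sigma,\sigma'$ of Gibbs measures $\mu,\mu'$,
\begin{equation}\label{dom}
\text{if a.s.\ $\{z:\sigma_z>\sigma'_z\}$ has no infinite cluster, then $\mu'$ stochastically dominates $\mu$.}
\end{equation}
In particular, a Gibbs measure with no infinite minus cluster is $\mu^+$.

\section{Outline of the proof}\label{s:outline}

Theorem \ref{th:main} follows from three auxiliary theorems. Their statements need a few definitions.

Give each link $\ell$ at the edge $e$ the weight $y_\ell=e^{-J_e}$. For a set $\eta$ of links, let $y^\eta$ be the product of their weights and $\partial\eta$ the set of vertices of odd degree. For a finite subgraph $G$ of $\bH$ put
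\[
Z_G(A)=\sum_{\eta\subset G:\,\partial\eta=A}y^\eta,\qquad
P^A_G(\eta)=\frac{y^\eta\,\one\{\partial\eta=A\}}{Z_G(A)},\qquad
g_G(A)=\frac{Z_G(A)}{Z_G(\varnothing)}.
\]
For edges $u,v$ we abbreviate $\{u\}\sd\{v\}$ to $uv$, and we write $g_G(u,v)=g_G(uv)$ and $d_G=-\log g_G$. A subscript $\Lambda$ refers to the graph of the links inside the box $\Lambda$. Under $\mu^\tau_\Lambda$ the contours have law $P^A_\Lambda$, where $A$ is the set of boundary edges at which $\tau$ changes sign. As recalled in Appendix \ref{app}, $d_\Lambda$ is a pseudometric that decreases as $\Lambda$ grows. Its limit is $d=-\log g$.

For distinct edges $a,b$ of $\partial\Lambda$, the {\it Dobrushin boundary condition} is plus on the counterclockwise arc from $a$ to $b$ and minus elsewhere. It is indicated by the superscript $ab$. Under it, $\Gamma$ is a single path. A site $z$ is {\it $R$-pinned} if for every box $\Lambda\supset B_{R+1}(z)$ there are $a,b$ and an edge $f$ of $B_R(z)$ such that $\kappa_f\pi^{ab}_\Lambda(f)\ge1/R$.

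\begin{theorem}\label{th:red}
For almost every $J$, if some Gibbs measure is not a mixture of $\mu^+$ and $\mu^-$, then the origin is $R$-pinned for some integer $R$.
\end{theorem}

A {\it line} of slope $s\in\R$ is an extremal Gibbs measure $\mu$ under which the following holds almost surely. There is exactly one interface $\gamma$. Its first coordinate tends to $-\infty$ at one end and to $+\infty$ at the other, the plus spins along it are on its upper side, and its points $(t,k)$ satisfy $k/t\to s$ as $|t|\to\infty$. Then $\gamma$ crosses each vertical $V_t=\{t\}\times\R$, $t\in\Z$, at finitely many edges. Let $Y_\mu(t)\in\Z$ be the smallest median of the height of the lower endpoint of the lowest crossing. Clearly $Y_\mu(t)/t\to s$.

A {\it stationary family of lines} is a random countable set $\cL$ of lines for $J$, possibly defined with additional randomness, such that the law of $(J,\cL)$ is translation invariant. Its {\it intensity} is
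\[
\lambda=\E\,\#\{\mu\in\cL:Y_\mu(0)=0\}.
\]
We also need the following decay property:
\begin{equation}\label{decay}
\text{a.s., for each edge $e$ there is $K<\infty$ such that $g(e,f)\le Ke^{-|e-f|/K}$ for all $f$.}
\end{equation}

\begin{theorem}\label{th:fam}
Suppose that $J$ is ergodic and the origin is $R$-pinned with positive probability. Then \eqref{decay} holds and, possibly after exchanging the coordinate axes, there is a stationary family of lines with $0<\lambda<\infty$.
\end{theorem}

\begin{theorem}\label{th:nofam}
If \eqref{decay} holds, there is no stationary family of lines with $0<\lambda<\infty$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{cor:main}, assuming Theorems \ref{th:red}--\ref{th:nofam}]
Almost every ergodic component of $J$ satisfies (H1) and (H2). By Theorems \ref{th:fam} and \ref{th:nofam}, the origin is almost surely not $R$-pinned for any $R$. Theorem \ref{th:red} now gives Theorem \ref{th:main}. Every local limit of measures $\mu^{\tau_n}_{B_n}$ is a Gibbs measure, hence a mixture of $\mu^\pm$. These have no interface by Lemma \ref{lm:pure} below, and the corollary follows.
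\end{proof}

Section \ref{s:piv} develops facts about the probabilities $\pi^\tau_\Lambda(f)$. Theorem \ref{th:red} is proved in Section \ref{s:red}, by transplanting a long plus path and a long minus path from a given Gibbs measure to a system with at most six sign changes on its boundary.

Theorem \ref{th:fam} is proved in Section \ref{s:fam}. In a box of side $n$, order $n$ randomly chosen Dobrushin conditions account for a positive fraction of the pinned sites. Each accounts for $O(n)$ of them. Seen from a typical site, these interfaces converge to a stationary family.

Theorem \ref{th:nofam} is proved in Section \ref{s:nofam}. Distinct lines must have distinct slopes. Sort by slope the lines that cross a long vertical window. Neighbors in this order usually cross the window far apart, so it is expensive to divert either one through the crossing point of the other. By planarity, however, these costs add up to at most a constant times the length of the window.

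Appendix \ref{app} contains the deterministic contour inequalities used throughout.

\section{Pure phases and pivotal edges}\label{s:piv}

Let $\phi^0$ and $\phi^1$ be the infinite-volume free and wired random-cluster measures for $J$. They are the laws of the open edges under the free Ising state $\mu^0$ and under $\mu^\pm$, respectively.

\begin{lemma}\label{lm:pure}
For almost every $J$, $\mu^+$ has no infinite minus cluster, $\phi^0=\phi^1$, and this measure has at most one infinite open cluster.
\end{lemma}

\begin{proof}
The joint law of $J$, a sample of $\mu^0$ and its open edges is stationary. Given $J$, the spins have finite energy, and so do the states of the edges with $J_e>0$. By (H2), any finitely many infinite open clusters can be joined through such edges. The argument of Burton and Keane \cite{BK} therefore shows that there is at most one infinite open cluster, and at most one infinite spin cluster of each sign. Almost every extremal component $\mu$ of $\mu^0$ inherits these properties.

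By tail triviality there is a sign, say minus, that $\mu$-almost surely is carried by no infinite open cluster. Reversing the spins on all finite open clusters preserves $\mu$ and produces a configuration that is at least $-\sigma$. So $\sigma$ stochastically dominates $-\sigma$.

We claim that $\mu$ has no infinite minus cluster. This is a case of \cite[Theorem 1]{GHZ}, whose argument we repeat. Suppose the contrary. For an arc $I$ of $\partial B_r$, let $\alpha(I)$ be the probability that no infinite minus path starts in $I$ and then stays outside $B_r$. By FKG, $\alpha(I\cup I')\ge\alpha(I)\alpha(I')$. By the domination, $\alpha\ge1/2$ on single sites. For large $r$ we have $\alpha(\partial B_r)<10^{-4}$. A shortest arc with a given starting point and $\alpha<1/5$ has $\alpha\ge1/10$, so we can cut off four consecutive disjoint arcs with $\alpha<1/5$. By the domination the same bound holds for plus paths. Hence with positive probability the four arcs send out infinite paths of signs $-,+,-,+$. Making all spins in $B_r$ plus then leaves two infinite minus clusters, which is a contradiction.

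Thus $\mu=\mu^+$, which proves the first assertion. It also follows that $\mu^0$ is a mixture of $\mu^\pm$, so $\phi^0=\phi^1$.
\end{proof}

\begin{lemma}\label{lm:cpt}
The following holds for almost every $J$. Let $\Lambda_n\uparrow\Z^2$, and let $\tau_n$ be boundary conditions such that $\kappa_f\pi^{\tau_n}_{\Lambda_n}(f)\to0$ for each edge $f$. Then the law of the contours converges locally to their law under $\mu^+$. In particular, $\mu^{\tau_n}_{\Lambda_n}(e\in\Gamma)\to0$ for each edge $e$.
\end{lemma}

\begin{proof}
The open edges have law $\psi_n=\phi^1_{\Lambda_n}(\,\cdot\mid\cD)$, where $\cD$ is the event that no open path joins boundary sites on which $\tau_n$ has opposite signs. Let $E_r$ be the event that $B_r$ is joined by open paths to boundary sites of both signs. For large $n$, such paths lie in the infinite component of $\{J>0\}$. By (H2) their starting points are connected through edges with $J_e>0$ inside some $B_{r'}$, where $r'$ does not depend on $n$. Open the edges of a connecting path one at a time, and stop just before $\cD$ would fail. The next edge $f$ then has its endpoints joined to opposite signs. This map is boundedly many-to-one and changes probabilities by a bounded factor. Hence $\psi_n(E_r)\to0$.

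The event $E_r$ is determined by the edges outside $B_r$. On its complement, $\cD$ does not constrain the edges inside, so their conditional law lies between the free and wired measures of $B_r$. Lemma \ref{lm:pure} gives $\psi_n\to\phi^1$.

By uniqueness of the infinite open cluster, with probability close to one all large open clusters that meet a fixed box coincide. The other clusters carry independent uniform signs. This determines the limiting law of the spins up to a global reversal, and hence the limiting law of the contours. The last assertion holds because $\mu^+$ has no interface.
\end{proof}

For a box $\Lambda$ and an edge $f$ put $q_f(a,b)=P^{ab}_\Lambda(f\text{ lies on a contour})$. When $a=b$ this refers to the plus boundary condition and does not depend on $a$. Put $p_f(a,b)=q_f(a,b)-q_f(a,a)$. Part (ii) of the next lemma combines the counting of pivotal edges in \cite{AKN} with the level-one inequality \cite{Tal}.

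\begin{lemma}\label{lm:piv}
Let $\Lambda$ be a box, and let $f$ range over the edges with an endpoint off $\partial\Lambda$.
\begin{enumerate}[{\rm(i)}]
\item $\pi^{ab}_\Lambda(f)\le p_f(a,b)\le\mu^{ab}_\Lambda(f\in\Gamma)$. Also $\pi^\tau_\Lambda(f)\le\mu^\tau_\Lambda(f\in\Gamma)$ for every $\tau$.
\item $\sum_f(\kappa_f\pi^{ab}_\Lambda(f))^2\le d_\Lambda(a,b)$, and $\sum_f(\kappa_f\pi^\tau_\Lambda(f))^2\le J(\partial\Lambda)$ for every $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f=\{z,z'\}$, and let $E$ be the event that $z$ and $z'$ are joined by open paths to each other or both to the boundary. Then
\[
\mu^{ab}_\Lambda(\sigma_z\sigma_{z'})=\phi^1_\Lambda(E\mid\cD)-2\pi^{ab}_\Lambda(f)
\quad\text{and}\quad
\mu^+_\Lambda(\sigma_z\sigma_{z'})=\phi^1_\Lambda(E).
\]
Since $E$ is increasing and $\cD$ is decreasing, FKG gives the first inequality. Given $\Gamma$, the other contours have law $P^\varnothing$ in the graph with $\Gamma$ removed. So the second inequality follows from \eqref{mono}. Finally, a contour between two sites that are both joined to the boundary by monochromatic paths cannot be a loop.

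(ii) Sample $\phi^1_\Lambda$ by taking $\sigma$ from $\mu^+_\Lambda$ and independent Bernoulli$(\kappa_f)$ variables $X_f$, and opening $f$ if $X_f=1$ and its endpoints agree. The event $\cD$ is decreasing in $X$. The event that $X_f=0$ and $X_f$ is pivotal for $\cD$ is the event that $\cD$ holds and the endpoints of $f$ are joined to sites of opposite $\tau$-signs. Consequently
\[
c_f:=E[\kappa_f-X_f\mid\cD]=\kappa_f\pi^\tau_\Lambda(f).
\]
By Jensen's inequality and Hoeffding's lemma,
\[
4\sum_fc_f^2\le\log E\bigl[e^{4\sum_fc_f(\kappa_f-X_f)}\bigm|\cD\bigr]\le2\sum_fc_f^2-\log\phi^1_\Lambda(\cD).
\]
Now $\phi^1_\Lambda(\cD)$ is the ratio of the partition functions with boundary conditions $\tau$ and plus, with the interactions between boundary spins omitted. This ratio is at least $e^{-2J(\partial\Lambda)}$. In the Dobrushin case it is also at least $g_\Lambda(a,b)$.
\end{proof}

\section{Reduction to Dobrushin boundary conditions}\label{s:red}

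\begin{proof}[Proof of Theorem \ref{th:red}]
Fix $J$ for which Lemmas \ref{lm:pure} and \ref{lm:cpt} hold, and suppose the origin is not $R$-pinned for any $R$. Then there are boxes $\Lambda_n\uparrow\Z^2$ with $\max_{a,b}\kappa_f\pi^{ab}_{\Lambda_n}(f)\to0$ for each $f$.

\smallskip
{\it Step 1: boundary conditions with few sign changes.}
Lemma \ref{lm:cpt} gives $\max_{a,b}\mu^{ab}_{\Lambda_n}(e\in\Gamma)\to0$ for each $e$. If $\tau$ changes sign on the set $A$, then \eqref{path} gives
\[
\mu^\tau_\Lambda(e\in\Gamma)\le\sum_{\{a,b\}\subset A}\mu^{ab}_\Lambda(e\in\Gamma).
\]
So, for any sequence $\tau_n$ with at most six sign changes,
\begin{equation}\label{few}
\mu^{\tau_n}_{\Lambda_n}(\Gamma\text{ meets }B_r)\to0\quad\text{for each }r.
\end{equation}
By Lemmas \ref{lm:piv}(i) and \ref{lm:cpt}, the contours then converge in law to those of $\mu^+$. Fix neighboring sites $z_+,z_-$, and let $U_r$ be the event that a plus path joins $z_+$ to $\partial B_r$ and a minus path joins $z_-$ to $\partial B_r$. On $U_r$ the contour between these sites reaches $\partial B_r$. Hence
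\begin{equation}\label{noarms}
\lim_{r\to\infty}\limsup_{n\to\infty}\mu^{\tau_n}_{\Lambda_n}(U_r)=0.
\end{equation}

\smallskip
{\it Step 2: choice of $\tau_n$.}
Suppose $\mu\ne\mu^\pm$ is an extremal Gibbs measure. It has infinite clusters of both signs, and so it has an interface. Thus for some neighbors $z_\pm$, with positive probability $z_+$ lies in an infinite plus cluster and $z_-$ in an infinite minus cluster. Put $c_0=4^{-7}$. By martingale convergence there is an event $\Xi$ that prescribes finitely many spins, including $\sigma_{z_\pm}=\pm1$, such that under $\nu=\mu(\,\cdot\mid\Xi)$ both clusters are infinite with probability at least $1-c_0/2$.

Let $C_\pm$ be the cluster of $z_\pm$ inside $\Lambda_n$. For a set $I$ of boundary sites put $\alpha_\pm(I)=\nu(C_\pm\cap I=\varnothing)$. By FKG,
\begin{equation}\label{supm}
\alpha_\pm(I\cup I')\ge\alpha_\pm(I)\alpha_\pm(I').
\end{equation}
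If $I_1,\dots,I_4$ are disjoint arcs in cyclic order, planarity forbids that $C_+$ meets both $I_1$ and $I_3$ while $C_-$ meets both $I_2$ and $I_4$. So one of $\alpha_+(I_1),\alpha_-(I_2),\alpha_+(I_3),\alpha_-(I_4)$ is at least $1/4$.

Go around $\partial\Lambda_n$ and cut off the shortest arc with $\alpha_+<1/4$, then the shortest following arc with $\alpha_-<1/4$, and so on alternately. The boundary is exhausted before a fourth arc is completed. Detach the last site of each completed arc. A single site has $\alpha_++\alpha_-\ge1$. We have thus partitioned $\partial\Lambda_n$ into at most seven arcs, each with $\alpha_+\ge1/4$ or $\alpha_-\ge1/4$. Let $\tau_n$ be minus on the arcs with $\alpha_+\ge1/4$ and plus on the others. It has at most six sign changes, and by \eqref{supm}
\begin{equation}\label{avoid}
\alpha_+(\{\tau_n=-1\})\ge c_0,\qquad\alpha_-(\{\tau_n=1\})\ge c_0.
\end{equation}

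\smallskip
{\it Step 3: exchange of spins.}
Let $\sigma$ have law $\mu$, restricted to $\Lambda_n$. Let $\sigma'$ be independent with law $\mu^{\tau_n}_{\Lambda_n}$. Fix $r$. If $B_r$ is joined to the boundary in $\sigma'$ by paths of both signs, then $\Gamma$ meets $B_r$. So by \eqref{few}, for large $n$ there is a sign such that, with probability at least $1/3$, no path of that sign joins $B_r$ to $\partial\Lambda_n$ in $\sigma'$. Since \eqref{avoid} is symmetric, we may assume that this sign is plus. The following then occur together with probability at least $\mu(\Xi)c_0/6$:
\begin{enumerate}[(a)]
\item $\sigma\in\Xi$, both $C_+$ and $C_-$ reach $\partial\Lambda_n$, and $C_+$ avoids $\{\tau_n=-1\}$;
\item no plus path of $\sigma'$ joins $B_r$ to $\partial\Lambda_n$.
\end{enumerate}

Condition on the boundary spins, on the set $\{\sigma\ne\sigma'\}$ and on the spins off this set. On this set $\sigma$ is then an Ising model with couplings $2J$, fixed at the boundary sites and otherwise free. Sample its Edwards--Sokal clusters, and exchange $\sigma$ and $\sigma'$ on each cluster that contains no boundary site. This preserves the law of the pair. Call the new second configuration $\sigma''$.

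Assume (a) and (b). If a site of $C_+$ has $\sigma'=-1$, its Edwards--Sokal cluster lies in $C_+\cap\{\sigma'=-1\}$, which contains no boundary site by (a). Hence $\sigma''=1$ on $C_+$. If a site of $C_-\cap B_r$ has $\sigma'=1$, its cluster lies in $\{\sigma'=1\}$ and contains no boundary site by (b). Hence $\sigma''=-1$ on $C_-\cap B_r$. Therefore $\sigma''\in U_r$, and
\[
\mu^{\tau_n}_{\Lambda_n}(U_r)\ge\mu(\Xi)c_0/6
\]
for every $r$ and all large $n$. This contradicts \eqref{noarms}. So $\mu^\pm$ are the only extremal Gibbs measures.
\end{proof}

\section{From pinned sites to a stationary family of lines}\label{s:fam}

In this section $J$ is ergodic and the origin is $R$-pinned with positive probability. Put $\delta=1/(4R)$.

\subsection{A measure on Dobrushin boundary conditions}
Fix a box $\Lambda$. Let $a^+$ be the counterclockwise successor of the boundary edge $a$, and let $[a,a')$ denote a half-open counterclockwise arc of boundary edges. For $a\ne b$ define
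\[
m(a,b)=d_\Lambda(a,b)+d_\Lambda(a^+,b^+)-d_\Lambda(a^+,b)-d_\Lambda(a,b^+).
\]
This is symmetric, and it is nonnegative by Lemma \ref{lm:four}. We regard $m$ as a measure on ordered pairs. By telescoping, the mass of $[a,a')\times[b,b')$ is the quantity $\mathfrak m(a,a',b,b')$ of that lemma. In particular,
\begin{equation}\label{crofton}
m\bigl([u,v)\times[v,u)\bigr)=2d_\Lambda(u,v).
\end{equation}
The total mass is therefore $2S_\Lambda$, where $S_\Lambda=\sum_ad_\Lambda(a,a^+)$. Note that
\begin{equation}\label{perim}
d_\Lambda(a,b)\le S_\Lambda\le2J(\partial\Lambda).
\end{equation}

Call an edge $f$ {\it $R'$-regular} if, for all boxes $\Lambda\supset B_{R'+1}(f)$ and all $a,b$,
\[
\mu^{ab}_\Lambda(f\in\Gamma)\ge\delta\quad\Longrightarrow\quad
\kappa_{f'}\pi^{ab}_\Lambda(f')\ge1/R'\ \text{ for some edge $f'$ of $B_{R'}(f)$.}
\]
By Lemma \ref{lm:cpt}, every edge is $R'$-regular for all large $R'$. Let $\cR$ be a set of $R'$-regular edges that is a translation-covariant function of $J$. Call a site $z$ {\it good} if it is $R$-pinned and all edges of $B_R(z)$ belong to $\cR$. We require that the origin be good with positive probability. For now, $\cR$ can be the set of all $R'$-regular edges for a large $R'$. The {\it marks} of the pair $(a,b)$ are the edges in
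\[
M(a,b)=\{f\in\cR:\ B_{R'+1}(f)\subset\Lambda,\ \mu^{ab}_\Lambda(f\in\Gamma)\ge\delta\}.
\]

\begin{lemma}\label{lm:marks}
There are constants $c,C$, depending only on $R$ and $R'$, such that the following hold.
\begin{enumerate}[{\rm(i)}]
\item $\#M(a,b)\le Cd_\Lambda(a,b)$.
\item If $B_{r+R'+1}(z)\subset\Lambda$, then $B_r(z)$ contains at most $CJ(\partial B_{r+R'+1}(z))$ edges of $M(a,b)$.
\item If $z$ is good and $B_{R+R'+1}(z)\subset\Lambda$, then $m\{(a,b):M(a,b)\text{ meets }B_R(z)\}\ge c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each mark has an edge $f'$ nearby with $\kappa_{f'}\pi^{ab}_\Lambda(f')\ge1/R'$, and each $f'$ serves a bounded number of marks. So (i) follows from Lemma \ref{lm:piv}(ii). For (ii), let $B=B_{r+R'+1}(z)$ and let $\tau$ be the random spins on $\partial B$. Then $\pi^{ab}_\Lambda(f')\le E\pi^\tau_B(f')$ for $f'$ inside $B$. Apply Jensen's inequality and Lemma \ref{lm:piv}(ii) in $B$.

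For (iii), pinning and Lemma \ref{lm:piv}(i) provide $a_0,b_0$ and an edge $f$ of $B_R(z)$ with $\kappa_f\ge1/R$ and $p_0:=p_f(a_0,b_0)\ge4\delta$. Call $(a,b)$ {\it active} if $p_f(a,b)\ge\delta$. An active pair has $f\in M(a,b)$, again by Lemma \ref{lm:piv}(i). Suppose that the active pairs have mass at most $\e=\delta^2/(7R)$.

Let $a_1$ be the first edge after $a_0$ with $p_f(a_1,b_0)\le p_0-\delta$. It comes no later than $b_0$, because $p_f(b_0,b_0)=0$. Likewise let $b_1$ be the first edge after $b_0$ with $p_f(a_0,b_1)\le p_0-\delta$. We claim that all $(a,b)\in[a_0,a_1)\times[b_0,b_1)$ are active. By induction, the pairs in $[a_0,a)\times[b_0,b)$ are active, so this rectangle has mass at most $\e$. Then \eqref{sum} gives
\[
p_f(a,b)\ge p_f(a,b_0)+p_f(a_0,b)-p_0-3R\e\ge p_0-2\delta-3R\e\ge\delta.
\]
This proves the claim, and so $\mathfrak m(a_0,a_1,b_0,b_1)\le\e$. With $q_{ij}=q_f(a_i,b_j)$, inequalities \eqref{sum} and \eqref{prod} give
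\begin{align*}
\delta^2&\le(q_{00}-q_{10})(q_{00}-q_{01})\\
&=q_{00}(q_{00}+q_{11}-q_{10}-q_{01})-(q_{00}q_{11}-q_{10}q_{01})\le6R\e.
\end{align*}
This contradicts the choice of $\e$.
\end{proof}

\subsection{Positive surface tension}
Fix an edge $e_0$ at the origin. The function $z\mapsto\E\,d(e_0,e_0+z)$ is symmetric, subadditive and at most $C|z|$. Hence
\[
\theta(z)=\lim_{j\to\infty}j^{-1}\E\,d(e_0,e_0+jz)
\]
extends to a seminorm on $\R^2$. By Kingman's theorem, $j^{-1}d(e_0,e_0+jz)$ converges almost surely. By the triangle inequality its limit is invariant under all translations, so it equals $\theta(z)$.

\begin{lemma}\label{lm:norm}
The seminorm $\theta$ is a norm.
\end{lemma}

\begin{proof}
Take $\Lambda=B_n$. Good sites have positive density. So Lemma \ref{lm:marks}(i) and (iii) show that, with probability tending to one,
\begin{equation}\label{area}
\sum_{a,b}m(a,b)\,d_\Lambda(a,b)\ge c\sum_{a,b}m(a,b)\,\#M(a,b)\ge cn^2.
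\end{equation}
Suppose $\theta(\xi)=0$ for some $\xi\ne0$. We show that the left side is $o(n^2)$ in probability.

Fix $\e>0$. Choose a finite $\e$-dense subset of the boundary of $[-1,1]^2$ that contains the corners and has this property: if a straight line of direction $\xi$ through one of its points crosses the interior of the square, then the other boundary point of that line is also in the set. Scale by $n$ and round to edges of $\partial\Lambda$. These edges cut the boundary into arcs. Call a pair of them a {\it chord} if the corresponding points differ by a multiple of $\xi$.

Each chord $(u,v)$ has $\E\,d_\Lambda(u,v)=o(n)$. To see this, let $\e'>0$, and choose $z\in\Z^2\setminus\{0\}$ with direction within $\e'$ of $\xi$ and $\E\,d(e_0,e_0+z)<\e'|z|$. By dominated convergence the same bound holds for $d_{B_k}$ with some fixed $k$. String together $O(n/|z|)$ translates of $B_k$ by multiples of $z$, staying inside $\Lambda$ and within distance $O(\e'n)$ of the chord. Join the ends to $u$ and $v$ by paths of length $O(\e'n)$. The triangle inequality gives $\E\,d_\Lambda(u,v)\le C\e'n$ for large $n$.

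By \eqref{crofton}, the pairs $(a,b)$ that are separated by some chord have mass $o(n)$ in probability. By \eqref{perim} they contribute $o(n^2)$ to \eqref{area}. Any other pair lies in one arc, or in two arcs joined by a chord. For such a pair,
\[
d_\Lambda(a,b)\le4\max_IJ(I)+\max_{(u,v)}d_\Lambda(u,v),
\]
with maxima over arcs and over chords. Splitting the couplings at a level $T$ gives
\[
\limsup_{n\to\infty}n^{-1}\E\max_IJ(I)\le C\e T+C\max_e\E[J_e;J_e>T].
\]
This is as small as we like if $T$ is large and then $\e$ is small. Since $S_\Lambda/n$ is tight, we have contradicted \eqref{area}.
\end{proof}

\begin{lemma}\label{lm:decay}
Property \eqref{decay} holds.
\end{lemma}

\begin{proof}
Let $\theta(z)\ge c_1|z|$, and fix a large integer $k$. For each $z\in\partial B_k$ choose a $z$-periodic walk in $\bH$ through the edges $e_0+jz$, $j\ge0$, and call it a ray. Almost surely, $d(e_0,f)\ge c_1|f|/2$ for all sufficiently distant edges $f$ on these finitely many rays.

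Consider two consecutive rays, say through the right side of $B_k$. Each vertical column of triangles between the abscissae $n$ and $2n$ contains a path of $\bH$ from one ray to the other. These $n$ paths lie within bounded distance of a trapezoid of area at most $2n^2/k$. By the ergodic theorem, the sum of the couplings along all of them is at most $Cn^2/k$ for large $n$, with $C$ independent of $k$. So one of them has $d$-diameter at most $Cn/k$.

These connecting paths and pieces of the rays form a closed walk in $B_{3n}\setminus B_{n/2}$ that surrounds the origin. If $k$ is large enough, $d(e_0,f)\ge c_1n/8$ for all edges $f$ on this walk. Since $\bH$ has maximal degree three, every path from $e_0$ to an edge $v$ outside $B_{3n}$ passes through one of them. By \eqref{concat},
\[
g(e_0,v)\le\sum_fg(e_0,f)\le Cn^2e^{-c_1n/8}.
\]
This proves \eqref{decay} for $e_0$. The triangle inequality extends it to every edge.
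\end{proof}

Now remove from $\cR$ the edges $e$ for which the bound in \eqref{decay} fails with a fixed constant $K$. For large $K$ the origin is still good with positive probability, and Lemma \ref{lm:marks} still holds.

Orient the contours with the plus spins on their left. For a set $M$ of edges and $f\in M$, follow the contour through $f$ until it next meets $M$ or ends. Let $\rho_M(f)$ be the largest distance from $f$ of an edge on this piece, and put $\rho_M(f)=0$ if $f$ is on no contour.

\begin{lemma}\label{lm:length}
With $M=M(a,b)$, we have
$\ \sum_{f\in M}\mu^{ab}_\Lambda\bigl(1+\rho_M(f)\bigr)\le C\bigl(1+d_\Lambda(a,b)\bigr)$.
\end{lemma}

\begin{proof}
By \eqref{loop}, the event that a mark $f$ lies on a loop contributes at most $\sum_v|v-f|\,g(f,v)^2\le C$ to the mean of $\rho_M(f)$. Let $f_1,\dots,f_k$ be the marks on $\Gamma$ in order. We may take $\Gamma$ to start at $a$. Let $v_j$ be the first edge at which $\rho_M(f_j)$ is attained. By \eqref{concat}, a given sequence $(f_1,v_1,\dots,f_k,v_k)$ has probability at most
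\[
e^{d_\Lambda(a,b)}\,g(a,f_1)\prod_{j=1}^kg(f_j,v_j)\prod_{j=1}^{k-1}g(v_j,f_{j+1}).
\]
Every factor $g$ has an argument in $\cR$ and so decays at rate $1/K$. Summing over the sequences gives
\[
\mu^{ab}_\Lambda\Bigl(\exp\Bigl\{\frac1{2K}\sum_j\rho_M(f_j)\Bigr\}\Bigr)\le e^{d_\Lambda(a,b)}\sum_{k\le\#M}C^k.
\]
Jensen's inequality and Lemma \ref{lm:marks}(i) finish the proof.
\end{proof}

\subsection{The stationary limit}

\begin{proof}[Proof of Theorem \ref{th:fam}]
Lemma \ref{lm:decay} gave \eqref{decay}. It remains to construct the family.

\smallskip
{\it Step 1: sampling.}
Tile the plane with translates of $B_n$, using a uniform offset independent of $J$. In each tile $\Lambda$ with $S_\Lambda\le C_1n$, sample a Poisson process of pairs with intensity $m$. For each sampled pair with $M(a,b)\ne\varnothing$, record the object $(\nu,M)=(\mu^{ab}_\Lambda,M(a,b))$, with the spins extended by plus outside $\Lambda$. This defines a point process $\Pi_n$ that is jointly stationary with $J$.

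Give measures the weak topology and nonempty edge sets the product topology. The space of objects is then locally compact, and the objects with a mark in a given box form a compact open set. By \eqref{perim} and Lemma \ref{lm:length}, the expected sum of $\nu(1+\rho_M(f))$ over all objects of a tile and all their marks is at most $Cn^2$. Thus, for each edge $f$,
\begin{equation}\label{palm}
\E\sum_{(\nu,M)\in\Pi_n:\,f\in M}\nu\bigl(1+\rho_M(f)\bigr)\le C,
\end{equation}
where contours are stopped at the boundary of their tile. In particular the processes $\Pi_n$ are tight. For $C_1$ large, with probability bounded away from zero the origin is good and lies deep inside a tile with $S_\Lambda\le C_1n$. By Lemma \ref{lm:marks}(iii), with probability bounded away from zero some object has a mark in $B_R$.

Let $(J,g,\Pi)$ be a subsequential limit in law of $(J,g,\Pi_n)$. The law of $(J,g)$ does not depend on $n$, so $g$ is the same function of $J$ in the limit. The limit is stationary, and $\Pi$ is nonempty with positive probability.

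\smallskip
{\it Step 2: properties of the limit.}
The distance from the origin to the boundary of its tile tends to infinity in probability. The events $\{\rho_M(f)\ge j\}$ are local, so \eqref{palm} holds for $\Pi$ by Fatou's lemma. Moreover, almost surely every object $(\nu,M)$ of $\Pi$ has the following properties.
\begin{enumerate}[(a)]
\item $\nu$ is a Gibbs measure for $J$.
\item Each $f\in M$ lies on an interface with $\nu$-probability at least $\delta$.
\item For each $r$, $B_r$ contains at most $CJ(\partial B_{r+R'+1})$ edges of $M$.
\item $\nu$-almost surely there is at most one interface.
\end{enumerate}
Each of (a)--(c) is a countable family of closed local conditions, and each of these conditions holds for $\Pi_n$ when the tile boundary is far away. For (d), let $E_r(e,f)$ be the event that $e$ and $f$ lie on two different contour arcs of $B_r$, both ending on $\partial B_r$. In a Dobrushin system, $E_r(e,f)$ requires that $e$ or $f$ be on a loop that reaches $\partial B_r$, or that $\Gamma$ visit $\partial B_r$ between $e$ and $f$. By \eqref{loop}, \eqref{path} and \eqref{concat},
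\[
\nu(E_r(e,f))\le\sum_{v\in\partial B_r}\Bigl(g(e,v)^2+g(f,v)^2+\frac{g(e,v)g(v,f)}{y^{\gamma_0}}\Bigr),
\]
where $v$ runs over edges and $\gamma_0$ is a fixed path from $e$ to $f$. This inequality passes to the limit. Its right side tends to zero as $r\to\infty$ by \eqref{decay}, which proves (d).

\smallskip
{\it Step 3: slopes.}
For each object draw an independent sample $\sigma$ from $\nu$. Keep the object if $\sigma$ has an interface $\gamma$ that meets $M$. Let $Q$ be the Palm measure of the triples $(\gamma,M,f)$ with $f\in M\cap\gamma$. That is, $Q$ counts the expected number of such triples per lattice site, viewed up to translation. By (b), $Q\ne0$. By \eqref{palm}, $Q(1+\rho_M(f))<\infty$.

In particular each mark on $\gamma$ has a successor. The map that moves $f$ to its successor is injective and commutes with translations. By mass transport it preserves the finite measure $Q$ and is almost everywhere invertible. So the marks on $\gamma$ form a sequence $(f_j)_{j\in\Z}$, and Birkhoff's theorem gives a random $\xi\in\R^2$ with
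\[
f_j/j\to\xi\quad\text{and}\quad\rho_M(f_j)/j\to0\qquad\text{as }j\to\pm\infty.
\]
If $\xi=0$, the number of marks in $B_r$ divided by $r$ tends to infinity. This contradicts (c), since $\liminf_rJ(\partial B_r)/r<\infty$ by Fatou's lemma. So $\xi\ne0$. After exchanging the axes if necessary, objects with $\xi_1\ne0$ occur with positive probability. Keep only these. Their interfaces run between $-\infty$ and $+\infty$ with slope $\xi_2/\xi_1$. Reverse all spins of an object if its plus side is the lower one.

\smallskip
{\it Step 4: extremal states.}
Having exactly one interface, with these properties, is a tail event, and the slope is tail measurable. So the extremal component of $\nu$ selected by $\sigma$ is almost surely a line. Let $\cL$ be the set of these lines. It is stationary and is nonempty with positive probability, so $\lambda>0$.

Each retained interface crosses $V_0$, and so has a mark $f$ whose distance from $V_0$ is at most $\rho_M(f)$. The expected number of such marks per unit height is at most $CQ(1+\rho_M(f))$. Send unit mass from the height of each of them to $Y_\mu(0)$, where $\mu$ is the associated line. Mass transport in the vertical direction gives $\lambda<\infty$.
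\end{proof}

\section{No stationary family of lines}\label{s:nofam}

In this section \eqref{decay} holds, and $\cL$ is a stationary family of lines with $0<\lambda<\infty$. For an integer $D\ge1$, say that a line $\mu$ is {\it $D$-tight at $t$} if, with $z=(t,Y_\mu(t))$,
\[
\mu\bigl(\gamma\cap V_t\subset B_D(z)\bigr)\ge9/10\qquad\text{and}\qquad J(B_{4D}(z))\le D^3.
\]
By the ergodic theorem, almost surely each line is $D$-tight at each $t$ for all large $D$.

\subsection{Distinct lines have distinct slopes}
Fix $D$. Two lines $\mu,\mu'$ {\it meet at $t$} if both are $D$-tight at $t$ and $|Y_\mu(t)-Y_{\mu'}(t)|\le D$.

\begin{lemma}\label{lm:neck}
If the set of $t$ at which $\mu$ and $\mu'$ meet is unbounded both above and below, then $\mu=\mu'$.
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'$ be independent samples with interfaces $\gamma,\gamma'$. The infinite plus cluster of $\sigma$ lies above $\gamma$, and the infinite minus cluster of $\sigma'$ lies below $\gamma'$. Hence every infinite cluster of $\{\sigma>\sigma'\}$ lies above $\gamma$ and below $\gamma'$. In particular it has bounded intersection with each vertical strip.

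Given $r$, choose meeting times $t_-<-r$ and $t_+>r$. Let $I_\pm$ be the set of sites of $V_{t_\pm}$ within distance $3D$ of $(t_\pm,Y_\mu(t_\pm))$. With probability at least $3/5$, both interfaces cross $V_{t_\pm}$ only within $I_\pm$. Then infinite clusters of $\{\sigma>\sigma'\}$ meet $V_{t_\pm}$ only in $I_\pm$. Now set $\sigma'=1$ on $I_-\cup I_+$. After this change no infinite cluster of $\{\sigma>\sigma'\}$ meets $B_r$. The change alters probabilities by a factor that is bounded in terms of $D$ alone.

Letting $r\to\infty$, we see that with positive probability $\{\sigma>\sigma'\}$ has no infinite cluster. This is a tail event, so it has probability one. By \eqref{dom}, $\mu'$ dominates $\mu$. Exchanging their roles gives $\mu=\mu'$.
\end{proof}

\begin{lemma}\label{lm:slopes}
Almost surely, distinct lines of $\cL$ have distinct slopes, and between any two of these slopes there is a third.
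\end{lemma}

\begin{proof}
Suppose the first assertion fails. Then for some $D$, with positive probability two distinct lines with a common slope $s\in[-D,D]$ meet. By Lemma \ref{lm:neck} they have a first or a last meeting time. The two cases are symmetric, so assume that first meetings occur with positive probability.

For $0<\e<1$ and $N<\infty$, call a site $(t,k)$ {\it special} if such a pair $\mu,\mu'$ has its first meeting at $t$, $Y_\mu(t)=k$, and both lines satisfy
\[
|Y(t')-k-s(t'-t)|\le\e|t'-t|+N\quad\text{for all }t'\in\Z.
\]
There is $c>0$ such that, for every $\e$ and a suitable $N=N(\e)$, each site is special with probability at least $c$.

A pair accounts for at most two special sites. If one of them lies in $[1,T]^2$ and $T$ is large, then $Y_\mu(0)$ and $Y_{\mu'}(0)$ lie in $[-(D+3)T,(D+3)T]$ and differ by at most $3\e T$. So both lie in one of $C/\e$ fixed intervals of length $6\e T$, where $C=C(D)$. By the ergodic theorem, each of these intervals contains $Y_\mu(0)$ for $(6\e\bar\lambda+o(1))T$ lines, where $\bar\lambda$ is a finite random variable. The fraction of special sites in $[1,T]^2$ is therefore at most $C\e\bar\lambda^2+o(1)$. Taking expectations gives $c\le\E\min(1,C\e\bar\lambda^2)$, which is false for small $\e$.

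If two slopes have no third between them, then for some rational number there is a unique line $\mu$ with the largest slope below that number. The existence of this line is invariant under vertical translations. On this event the law of the integer $Y_\mu(0)$ would be translation invariant, so the event is null.
\end{proof}

\subsection{The cost of a detour}
Fix a positive integer $L$. Let $d_-=-\log g_-$ and $d_+=-\log g_+$ be the limits as $n\to\infty$ of $d_\Lambda$ for $\Lambda=[-L,0]\times[-n,n]$ and $\Lambda=[0,L]\times[-n,n]$. For a line $\mu$, let $u_\mu,x_\mu,v_\mu$ be the vertical edges with lower endpoints $(t,Y_\mu(t))$ for $t=-L,0,L$. For an edge $w$ of $V_0$ define
\[
\Delta_\mu(w)=d_-(u_\mu,w)+d_+(w,v_\mu)-d_-(u_\mu,x_\mu)-d_+(x_\mu,v_\mu).
\]
This is the cost of diverting the line through $w$.

\begin{lemma}\label{lm:detour}
There is a constant $C_D$ such that, if $\mu$ is $D$-tight at $-L$, $0$ and $L$, then for all edges $w$ of $V_0$ and all $1\le r<L$,
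\[
e^{-\Delta_\mu(w)}\le C_D\Bigl(\mu\bigl(\gamma\text{ meets }B_r(w)\bigr)+\sum_{f\in\partial B_r(w)}g(w,f)^2\Bigr).
\]
\end{lemma}

\begin{proof}
For edges $u,v$ in a box $\Lambda$, let $A$ be the random set of sign changes of $\sigma$ on $\partial\Lambda$ and put
\[
h(u,v)=\mu\Bigl(\frac{g_\Lambda(A\sd uv)}{g_\Lambda(A)}\Bigr).
\]
If $\eta$ is the contour set and $\gamma_0$ is any path from $u$ to $v$ in $\Lambda$, this is the mean of the local function $y^{\eta\sd\gamma_0}/y^\eta$. So it does not depend on $\Lambda$. By \eqref{griff},
\begin{equation}\label{hlip}
g(u,u')\,h(u,v)\le h(u',v).
\end{equation}

Write $u,x,v$ for $u_\mu,x_\mu,v_\mu$. With probability at least $7/10$, all crossings of $V_{-L},V_0,V_L$ lie in $B_D(u),B_D(x),B_D(v)$. Let $x'$ and $x''$ be the first and last crossings of $V_0$. Let $u'$ be the last crossing of $V_{-L}$ before $x'$, and $v'$ the first crossing of $V_L$ after $x''$. The interface runs from $u'$ to $x'$ in the left strip and from $x''$ to $v'$ in the right strip. By \eqref{path} and \eqref{concat}, with the middle factor bounded by one,
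\[
\frac7{10}\le\sum_{u',x',x'',v'}g_-(u',x')\,g_+(x'',v')\,h(u',v')\le C_D'\,g_-(u,x)\,g_+(x,v)\,h(u,v).
\]
The second inequality uses the triangle inequality, \eqref{hlip}, and the bound on the couplings in the definition of tightness. Together with \eqref{hlip} it gives
\[
e^{-\Delta_\mu(w)}\le C_D\,g_-(u,w)\,g_+(w,v)\,h(u,v)\le C_D\,g(w,v)\,h(w,v).
\]
Finally, average \eqref{conn} over $A$ to get
\[
g_\Lambda(w,v)\,h(w,v)\le\mu\bigl(\text{a contour joins $B_r(w)$ to $\partial\Lambda$}\bigr)+\sum_{f\in\partial B_r(w)}g(w,f)^2,
\]
and let $\Lambda\uparrow\Z^2$.
\end{proof}

\subsection{The telescoping bound}

\begin{proof}[Proof of Theorem \ref{th:nofam}]
We choose parameters in the order below, so that the lines violating each condition have intensity at most $\lambda/20$. Each choice is possible by dominated convergence, because $\lambda<\infty$.
\begin{enumerate}[(1)]
\item Choose $D$ for the condition that $\mu$ is $D$-tight at $0$.
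\end{enumerate}
Now let $K$ be an arbitrary large number.
\begin{enumerate}[(1)]
\setcounter{enumi}{1}
\item Choose $r_1$ for the condition $\sum_{f\in\partial B_{r_1}(x_\mu)}g(x_\mu,f)^2\le e^{-K}$. This uses \eqref{decay}.
\item Choose $r_2$ for the condition that $\mu(\gamma\text{ meets }B_{r_1}(w))\le e^{-K}$ for all edges $w$ of $V_0$ with $|w-x_\mu|\ge r_2$. This uses the boundedness of $\gamma$ in vertical strips.
\item Choose $r_3$ for the following condition: for every other line $\mu'\in\cL$ with $|x_{\mu'}-x_\mu|<r_2$, there is $\mu''\in\cL$ with $|x_{\mu''}-x_\mu|\le r_3$ whose slope lies strictly between those of $\mu$ and $\mu'$. This uses Lemma \ref{lm:slopes}.
\end{enumerate}
Fix an integer $n\ge\max(40r_3,20/\lambda)$. Let $\mu_1,\dots,\mu_N$ be the lines with $0\le Y_\mu(0)<n$, in order of increasing slope, and write $u_i,x_i,v_i,\Delta_i$ for their data. Then $\E N=\lambda n$. Finally take $L>r_1$.

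Call $\mu_i$ {\it bad} if it violates one of (1)--(4), or is not $D$-tight at $-L$ or at $L$, or has $Y_{\mu_i}(0)\notin[r_3,n-r_3)$. By stationarity and vertical mass transport, the lines that are not $D$-tight at a given $t$ have the same intensity for every $t$. So the expected number of bad lines is at most $7\lambda n/20$, uniformly in $L$. Let $N'$ be the number of $i<N$ such that neither $\mu_i$ nor $\mu_{i+1}$ is bad. Then
\begin{equation}\label{many}
\E N'\ge\lambda n-1-\tfrac{14}{20}\lambda n\ge\lambda n/4.
\end{equation}
For such an $i$, condition (4) forces $|x_i-x_{i+1}|\ge r_2$. Conditions (2) and (3) and Lemma \ref{lm:detour} then give
\begin{equation}\label{lower}
\Delta_i(x_{i+1})+\Delta_{i+1}(x_i)\ge2\bigl(K-\log(2C_D)\bigr).
\end{equation}

Let $O_L$ be the event that the edges $u_i$ descend and the edges $v_i$ ascend as $i$ increases. Since the slopes are distinct, $\P(O_L)\to1$ as $L\to\infty$. On $O_L$, Lemma \ref{lm:four} shows that
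\[
F_i(w)=d_-(u_{i+1},w)-d_-(u_i,w)
\quad\text{and}\quad
G_i(w)=d_+(w,v_i)-d_+(w,v_{i+1})
\]
are nondecreasing functions of the height of $w\in V_0$. Let $w_0,w_1$ be the edges of $V_0$ with lower endpoints $(0,0)$ and $(0,n)$. Then
\begin{align*}
\Delta_i(x_{i+1})+\Delta_{i+1}(x_i)&=F_i(x_i)-F_i(x_{i+1})+G_i(x_{i+1})-G_i(x_i)\\
&\le F_i(w_1)-F_i(w_0)+G_i(w_1)-G_i(w_0).
\end{align*}
The last expression is nonnegative for every $i<N$, and its sum over $i$ telescopes. By the triangle inequality the sum is at most
\[
2d_-(w_0,w_1)+2d_+(w_0,w_1)\le8J(\{0\}\times\{1,\dots,n\}).
\]
The mean of the right side is $C_2n$, where $C_2$ depends only on the law of $J$. With \eqref{lower} this yields
\[
2\bigl(K-\log(2C_D)\bigr)\,\E[N';O_L]\le C_2n.
\]
Let $L\to\infty$. Since $N'\le N$ and $N$ is integrable, \eqref{many} gives $\bigl(K-\log(2C_D)\bigr)\lambda\le2C_2$. But $D$ was chosen before $K$, and $K$ is arbitrary. This contradiction proves the theorem.
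\end{proof}

\appendix

\section{Contour inequalities}\label{app}

Here $J$ is fixed and $G$ is a finite subgraph of $\bH$. By the high-temperature expansion, $g_G(A)$ is the correlation of the spins in $A$ for the ferromagnet on $G$ with couplings $\operatorname{artanh}y_\ell$. Weights $y_\ell=1$ are included by continuity. Griffiths' inequalities \cite[Ch.~3]{FV} say that $g_G(A)\in[0,1]$ is nondecreasing in the weights and in $G$, and that
\begin{equation}\label{griff}
g_G(A\sd B)\ge g_G(A)\,g_G(B).
\end{equation}
Thus $d_G$ satisfies the triangle inequality, and $g_G(u,v)\ge y^\gamma$ for any path $\gamma$ from $u$ to $v$ in $G$. The odds that a link $\ell$ is present under $P^\varnothing_G$ are $y_\ell\,g_{G\setminus\ell}(\partial\ell)$. Hence
\begin{equation}\label{mono}
P^\varnothing_G(\ell\in\eta)\ \text{ is nondecreasing in the weights and in $G$.}
\end{equation}

For a self-avoiding path $\gamma$ in $G$ between two edges of $\bT$, put $W_G(\gamma)=y^\gamma Z_{G\setminus\gamma}(\varnothing)/Z_G(\varnothing)$. Because degrees are at most three, a set with $\partial\eta=uv$ consists of a unique path from $u$ to $v$ and of loops disjoint from it. So $\sum_{\gamma:u\to v}W_G(\gamma)=g_G(u,v)$, and the path has law $W_G/g_G(u,v)$ under $P^{uv}_G$. The next lemma is a version of the backbone inequalities of \cite{Aiz82}.

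\begin{lemma}\label{lm:path}
For a self-avoiding path $\gamma$ from $u$ to $v$,
\begin{equation}\label{path}
P^A_G(\gamma\subset\eta)\le W_G(\gamma)\,\frac{g_G(A\sd uv)}{g_G(A)}\le\frac{W_G(\gamma)}{g_G(u,v)}.
\end{equation}
Let $u_0,\dots,u_k$ be edges and $H_1,\dots,H_k$ subgraphs of $G$. Summing over the self-avoiding concatenations $\gamma=\gamma_1\cdots\gamma_k$ in which $\gamma_j$ runs from $u_{j-1}$ to $u_j$ in $H_j$,
\begin{equation}\label{concat}
\sum_\gamma W_G(\gamma)\le\prod_{j=1}^kg_{H_j}(u_{j-1},u_j).
\end{equation}
\end{lemma}

\begin{proof}
The probability in \eqref{path} equals $W_G(\gamma)\,g_{G\setminus\gamma}(A\sd uv)/g_G(A)$. Apply monotonicity and \eqref{griff}.

By \eqref{mono}, the logarithmic derivative of $Z_{G\setminus\gamma}(\varnothing)/Z_G(\varnothing)$ in any weight off $\gamma$ is nonpositive. So $W_G(\gamma)\le W_H(\gamma)$ if $\gamma\subset H\subset G$. With $G_j=G\setminus(\gamma_1\cup\dots\cup\gamma_{j-1})$ we get
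\[
W_G(\gamma)=\prod_jW_{G_j}(\gamma_j)\le\prod_jW_{G_j\cap H_j}(\gamma_j).
\]
Sum over $\gamma_k$, then over $\gamma_{k-1}$, and so on, using $g_{G_j\cap H_j}\le g_{H_j}$.
\end{proof}

We use the switching lemma \cite{GHS,Aiz82} in the following form. Let $H\subset G$, and let $\eta$ and $\eta'$ be independent with laws $P^A_H$ and $P^B_G$. Put $\zeta=\eta\sd\eta'$. Let $\w$ consist of $\eta\cup\eta'$ and of further links of $G$, added independently with probabilities $y_\ell^2$. The triple $(\eta,\eta',\w)$ has probability $\Phi(\zeta,\w)/(Z_H(A)Z_G(B))$, where
\[
\Phi(\zeta,\w)=\prod_{\ell\in\zeta}y_\ell\prod_{\ell\in\w\setminus\zeta}y_\ell^2\prod_{\ell\in G\setminus\w}(1-y_\ell^2).
\]
Given $\zeta\subset\w$ with $\partial\zeta=A\sd B$, the set $\eta$ can be any subset of $\w\cap H$ with $\partial\eta=A$. If one exists, their number is the number $n(\w\cap H)$ of subsets with $\partial\eta=\varnothing$. So $(\zeta,\w)$ has probability
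\begin{equation}\label{switch}
\frac{\Phi(\zeta,\w)\,n(\w\cap H)}{Z_H(A)Z_G(B)}\;\one\{\partial\eta=A\text{ for some }\eta\subset\w\cap H\}.
\end{equation}
Write $\mathbf P^{A,B}_{H,G}$ for this law. Summing \eqref{switch} for two source pairs with the same symmetric difference gives
\begin{equation}\label{sw2}
\begin{aligned}
\mathbf P^{\varnothing,\varnothing}_{H,G}(u\leftrightarrow v\text{ in }\w\cap H)&=g_H(u,v)\,g_G(u,v),\\
\mathbf P^{\varnothing,A}_{G,G}(u\leftrightarrow v\text{ in }\w)&=g_G(u,v)\,g_G(A\sd uv)/g_G(A).
\end{aligned}
\end{equation}

\begin{lemma}\label{lm:conn}
Let $A$ be an even set of boundary edges of a box $\Lambda$. For edges $u,v$,
\begin{equation}\label{loop}
P^A_\Lambda(\text{$u$ and $v$ lie on a common loop})\le g(u,v)^2.
\end{equation}
If $B_r(w)\subset\Lambda$ and $v$ is an edge of $\Lambda$ outside $B_r(w)$, then
\begin{equation}\label{conn}
g_\Lambda(w,v)\,\frac{g_\Lambda(A\sd wv)}{g_\Lambda(A)}\le P^A_\Lambda\bigl(\Gamma\text{ meets }B_r(w)\bigr)+\sum_{f\in\partial B_r(w)}g(w,f)^2.
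\end{equation}
\end{lemma}

\begin{proof}
Let $G$ be the graph of $\Lambda$. Given $\Gamma$, the loops have law $P^\varnothing_H$ with $H=G\setminus\Gamma$. So \eqref{loop} follows from the first identity in \eqref{sw2}. By the second identity, the left side of \eqref{conn} is the probability that $w\leftrightarrow v$ in $\w$. Condition on the paths $\Gamma$ of the copy with sources $A$. If they avoid $B_r(w)$, then this connection joins $w$ to an edge $f$ of $\partial B_r(w)$ inside $\w\cap H$. Apply the first identity again.
\end{proof}

The first assertion of the last lemma is the $2\times2$ case of the total positivity of planar boundary correlations \cite{Lis}.

\begin{lemma}\label{lm:four}
Let $a,a',b,b'$ be boundary edges of a box $\Lambda$ in cyclic order, where consecutive ones may coincide. Then
\[
\mathfrak m=\mathfrak m(a,a',b,b'):=d_\Lambda(a,b)+d_\Lambda(a',b')-d_\Lambda(a',b)-d_\Lambda(a,b')\ge0.
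\]
For every edge $f$ not on $\partial\Lambda$ with $\kappa_f>0$,
\begin{align}
|q_f(a,b)+q_f(a',b')-q_f(a',b)-q_f(a,b')|&\le3\mathfrak m/\kappa_f,\label{sum}\\
|q_f(a,b)\,q_f(a',b')-q_f(a',b)\,q_f(a,b')|&\le3\mathfrak m/\kappa_f.\label{prod}
\end{align}
\end{lemma}

\begin{proof}
Use \eqref{switch} with $H=G$ the graph of $\Lambda$, for the source pairs $(ab,a'b')$ and $(a'b,ab')$. They have the same symmetric difference $\partial\zeta$. If $\w$ connects $a$ to $b$, then adding $\zeta$ to a connecting path modulo two shows that it connects $a'$ to $b'$. These two connections intersect by planarity, so $\w$ connects $a'$ to $b$. Therefore $\mathbf P^{ab,a'b'}$ is $\mathbf P^{a'b,ab'}$ conditioned on an event, and the probability of that event is
\[
\frac{Z_G(ab)Z_G(a'b')}{Z_G(a'b)Z_G(ab')}=e^{-\mathfrak m}.
\]
So $\mathfrak m\ge0$, and the two laws are within $\mathfrak m$ in total variation.

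Let $\ell$ be a link at $f$. If the two copies contain $\ell$ with probabilities $q$ and $q'$, then
\[
\mathbf P(\ell\in\zeta)=q+q'-2qq'\quad\text{and}\quad\mathbf P(\ell\notin\w)=\kappa_f(1-q-q'+qq').
\]
Solving for $q+q'$ and $qq'$ gives \eqref{sum} and \eqref{prod}.
\end{proof}

\end{document}
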